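\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\K}{\mathbb K}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}\newcommand{\cA}{\mathcal A}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Orb}{\mathrm{Orb}}\newcommand{\one}{\mathbf 1}\newcommand{\bb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\title{A secondary term for the $2$-Selmer groups of Mordell curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\renewcommand{\abstractname}{Abstract.}
\begin{abstract}
For $3\nmid k$ the $2$-Selmer groups of the curves $y^2=x^3+DB^k$ are known to have average size $3$. We show that the sum of their sizes over $B\le X$ has an explicit secondary term at the scale $X^{5/6}$, with error $O(X^{4/5+\eps})$. For each of the four families $y^2=x^3+B^k$ the secondary term is negative.

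The proof counts orbits on a quadric cone by means of a period of a Siegel Eisenstein series.
\end{abstract}

\section{Introduction.}
To average $2$-Selmer groups over curves of $j$-invariant $0$ one must count orbits on a quadric. This has so far been done by combining the circle method with the geometry of numbers, which identifies the limit of the average but not the term that follows it. Here we determine that term.

Write $E_B:y^2=x^3+B$. Ruth \cite{R} bounded the average of $\#\Sel_2(E_B)$ by $3$. Alp\"oge \cite{A} showed that the average of $\#\Sel_2(E_{B^k})$ equals $3$ when $3\nmid k$ and $B$ is subject to finitely many congruence conditions, with full details for $k\equiv1\pmod 6$. Alp\"oge, Bhargava and Shnidman \cite{ABS} proved that the average is $3$ in every cubic twist family, and their count of integral orbits saves an unspecified small power. For the family of all elliptic curves, in which ours has density zero, Shankar and Taniguchi \cite{ST} found a secondary term.

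\subsection{Main theorem.}
Call $\cB\subseteq\Z^+$ \emph{admissible} if $\cB=\Z^+\cap\prod_p\cB_p$, where each $\cB_p\subseteq\Z_p$ is nonempty, open and closed, and for all large $p$ either $\cB_p=\Z_p-p^{m_p}\Z_p$ with $m_p\ge2$, or $\cB_p=\Z_p$ (in which case $m_p:=\infty$). Sets defined by finitely many congruence conditions are admissible, and so are the squarefree integers. Let $\mathrm d(\cB)$ be the density of $\cB$.

\begin{thm}\label{main}
Let $k,D\in\Z$ with $3\nmid k$ and $D\ne0$, and let $\cB$ be admissible. Then
$$\sum_{B\in\cB,\ B\le X}\#\Sel_2(E_{DB^k}/\Q)=3\,\mathrm d(\cB)X+\mathfrak c\,X^{5/6}+O(X^{4/5+\eps}),$$
where $\mathfrak c=\mathfrak c(k,D,\cB)$ is given by \eqref{r56} and \eqref{const}.
\end{thm}

Negative $B$ are covered by changing the sign of $D$ when $k$ is odd. Next we determine the sign of the secondary term, and hence the exact rate of convergence.

\begin{thm}\label{sign}
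If $3\nmid k$, there is a $c_k>0$ such that
$$\mathop{\mathrm{Avg}}_{0<|B|\le X}\#\Sel_2(E_{B^k}/\Q)=3-c_kX^{-1/6}+O(X^{-1/5+\eps}).$$
For $k$ even the same holds for $E_{DB^k}$, with a positive constant depending on $D$. This includes the curves $x^3+y^3=B$.
\end{thm}

Put $\theta:=2/3$ if, for all large $p$, either $m_p=3$, or $m_p\ge4$ and $k$ is even. Otherwise put $\theta:=15/19$.

\begin{thm}\label{cont}
In the setting of Theorem \ref{main}, the series $\sum_{B\in\cB}\#\Sel_2(E_{DB^k}/\Q)B^{-s}$ continues to $\Re s>\theta$, with polynomial growth in vertical strips, and with no singularities other than at most simple poles at $1$ and $5/6$.
\end{thm}

So with a smooth cutoff the error is $O(X^{\theta+\eps})$. The natural goal is the exponent $2/3$, where our Eisenstein series has its next pole. We reach it only for smooth cutoffs and only in the families with $\theta=2/3$. We add nothing for $3\mid k$: the family is constant if $6\mid k$, and otherwise it is a quadratic twist family, for which see \cite{KS}.

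\subsection{Main technique.}
Using the Hessian, we represent the Selmer elements in all these families by binary quartic forms with $I=0$ and $|J|\asymp B$. The quadric $I=0$ is the Lagrangian Grassmannian of $\mathrm{Sp}_4$, so summing over its rational points gives a Siegel Eisenstein series. The period of this series over $\mathrm{PGL}_2$ is a Dirichlet series counting our orbits. It has poles at $1$ and $5/6$ and a functional equation of degree $9$, which accounts for the exponent $4/5$.

To pass from integral orbits to Selmer elements we must sieve at the primes with $p^2\mid B$, and there is little room between $4/5$ and $5/6$. Two facts make the sieve free of loss. First, the main correction at $p$ comes from a lattice on which $I$ is a multiple of a unimodular form, so that it satisfies the level one functional equation. Second, a quartic with $I=0$ is a plane of binary cubic forms, and counting these planes by their shortest vectors gives an essentially optimal tail estimate.

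\section{Acknowledgments.}
We follow \cite{A,ABS} in treating twisted families by changing local conditions. The plan of combining a functional equation, a uniform form of Landau's method \cite{LTT} and a sieve comes from the work of Shintani \cite{Sh}, Taniguchi--Thorne \cite{TT} and Bhargava--Taniguchi--Thorne \cite{BTT} on cubic rings and fields. Counting points on flag varieties by Eisenstein series goes back to \cite{FMT}, and the regularized integral is Zagier's \cite{Z}.

\section{Selmer groups as weighted orbit counts.}\label{orbits}
Let $V$ be the space of forms $F=(a,b,c,d,e):=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$, and put
$$I:=12ae-3bd+c^2,\qquad J:=72ace+9bcd-27ad^2-27b^2e-2c^3,\qquad\beta:=-J/27.$$
The group $G:=\mathrm{PGL}_2$ acts by $gF:=(\det g)^{-2}F((x,y)g)$ and preserves $I$ and $\beta$. Let $Y:=\{F\ne0:I(F)=0\}$, let $Y^*\subset Y$ be the locus $\beta\ne0$, and let $F_\beta:=x^3y+\beta y^4$. Note that $\lambda F_\beta=\mathrm{diag}(\lambda,1)F_{\lambda^3\beta}$.

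We recall the standard theory over a field $\K$ of characteristic $0$ (see \cite[\S3.1]{BS} and \cite{BG}). The forms in $Y^*$ with given $\beta$ make up one geometric orbit, with stabilizer $E_\beta[2]$. The roots of $F$ are a torsor under this group, with class $[F]\in H^1(\K,E_\beta[2])$. The map $F\mapsto[F]$ identifies the $G(\K)$-orbits with the kernel of $H^1(\K,E_\beta[2])\to H^1(\K,G)$; over $\Q$, membership in this kernel can be tested locally. The orbits for which $z^2=F$ is soluble correspond to the Kummer image of $E_\beta(\K)$. The image of the point $(-m,0)\in E_{m^3}$ is represented by a multiple of
\begin{equation}\label{tors}x^4+6mx^2y^2-3m^2y^4.\end{equation}
Over $\Q_p$ we call $F$ unramified if $[F]$ is.

The Hessian of $F_\beta$ is $-9x^4+72\beta xy^3$. It lies in $Y^*$, has a rational root, and has invariant $-36^3\beta^2$. For $F\in Y^*$ put $B:=\beta(F)/D_0$, where
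\begin{align*}
D_0&:=|D|,&F^\dagger&:=\mathrm{sgn}(D)\,B^{(k-1)/3}F&&\text{if }k\equiv1\pmod3,\\
D_0&:=D^2,&F^\dagger&:=-(36D)^{-1}B^{(k-2)/3}\,\mathrm{Hess}(F)&&\text{if }k\equiv2\pmod3.
\end{align*}
Then $F\mapsto F^\dagger$ is an equivariant map from $\{\beta=D_0B\}$ to $\{\beta=DB^k\}$. Both have stabilizers of order $4$, so it is an isomorphism. It satisfies $[F^\dagger]=[F]$ and $(\lambda F)^\dagger=\lambda^kF^\dagger$. Let $\phi_p$ be the indicator function of those $F\in Y^*(\Q_p)$ for which $B\in\cB_p$ and $z^2=F^\dagger$ is soluble.

For a product $\psi=\prod_p\psi_p$ of $G(\Q_p)$-invariant functions, put
$$\xi(s,\psi):=\sum_{F\in G(\Q)\backslash Y^*(\Q),\ \beta(F)>0}\frac{\psi(F)}{\#\Stab(F)}\,\beta(F)^{-s},$$
and let $N(X,\psi)$ be the sum of the coefficients with $\beta\le X$. Real solubility is automatic, so the coefficient of $\xi(s,\phi)$ at $D_0B$ is $\one_\cB(B)\,\#\Sel_2(E_{DB^k})/\#E_{DB^k}[2](\Q)$. The denominator is $1$ unless $D_0B$ is a cube, and in that case $\#\Sel_2\ll B^\eps$. We may therefore ignore it.

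For $p\le\infty$ and a quadratic character $\chi$ of $\Q_p^\times$, define
$$\mu_p(\psi_p):=\int_{\Q_p}\ \sum_{F\in G(\Q_p)\backslash Y^*(\Q_p),\ \beta(F)=\beta}\frac{\psi_p(F)}{\#\Stab(F)}\,d\beta,\qquad
\Omega_\chi(F):=\int_{\Q_p}\frac{\chi(F(x,1))}{|F(x,1)|^{1/2}}\,dx.$$
The function $\Omega_\chi$ is $G(\Q_p)$-invariant. The two residues of $\xi(s,\psi)$ will be
\begin{align}
r_1(\psi)&:=\prod_{p<\infty}\mu_p(\psi_p)+\prod_{p<\infty}\int_{\Q_p}\psi_p(F_\beta)\,d\beta,\\
r_{5/6}(\psi)&:=\frac14\sum_{\chi^2=1}\Omega_{\chi_\infty}(F_1)\,L(\tfrac12,\chi)\prod_{p<\infty}\frac{\mu_p(\psi_p\Omega_{\chi_p})}{L_p(\frac12,\chi)},\label{r56}
\end{align}
where $\chi$ runs over characters of $\A^\times/\Q^\times\R^+$. The Kummer image at $p$ has order $|2|_p^{-1}\#E[2](\Q_p)$ and contains $0$, so $r_1(\phi)=(2+1)\,\mathrm d(\cB)/D_0$. We set
\begin{equation}\label{const}\mathfrak c:=\tfrac65D_0^{5/6}\,r_{5/6}(\phi).\end{equation}

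\section{Proof of Theorems \ref{main} and \ref{cont}.}
Throughout, $s=\sigma+i\tau$ and $\eps>0$ is small. Implied constants may depend on $k,D,\cB,\eps$, except those in exponents, which are absolute.

\subsection{Reduction to point counting.}
Let $S$ be a finite set of primes containing the divisors of $6D$, all primes below a large absolute constant, and all primes not covered by the hypotheses on large $p$. For a function $\Theta$ on $Y(\Q_p)$ put
$$(\delta\Theta)(F):=\Theta(F/p),\qquad\Orb(\Theta)(F):=\int_{G(\Q_p)}\Theta(g^{-1}F)\,dg,$$
where $K_p:=G(\Z_p)$ has volume $1$. Let $\Lambda_0:=V(\Z_p)$ and $\Lambda_1:=\{(a,pb,pc,pd,p^2e):a,\dots,e\in\Z_p\}$. Observe that $p^{-1}\Lambda_1$ is a translate of $\Lambda_0$ under $\mathrm{SO}(I)(\Q_p)$.

A \emph{piece} at $p\notin S$ is a function $\Theta\ge0$ of one of the following two kinds. Each comes with a \emph{depth} $j\in\{0,1,2,3\}$, such that $p^j\mid\beta$ on its support, and a \emph{cost} $\kappa$.
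\begin{enumerate}
\item[(a)] $\bb_i:=(p+1)^i(1-p^2\delta^2)^{-1}\one_{\Lambda_i}$ for $i=0,1$. Here $j=2i$ and $\kappa=i$.
\item[(b)] A function bounded by $(p+1)^i$, supported on $\Lambda_i-p\Lambda_i$, depending only on $F\bmod p\Lambda_i$, and invariant under scaling by squares of units. Here $\kappa=5+i$ if it is invariant under all units, and $\kappa=\frac{11}2+i$ otherwise.
\end{enumerate}
At $p\in S$ the pieces are a fixed finite set of nonnegative functions in $C_c^\infty(Y^*(\Q_p))$, stable under scaling by units, which is supplied by the next lemma. For squarefree $q$, a \emph{global piece of level $q$} is a product $\Theta=\prod\Theta_p$ of pieces with $\Theta_p=\bb_0$ whenever $p\notin S$ and $p\nmid q$. We attach to it
$$A_1:=\prod_{p\notin S}p^{-j_p},\qquad A_0:=\prod_{p\notin S}p^{\kappa_p}.$$

\begin{lem}[The local decomposition.]\label{local}
For every $p$ there is an expansion $\phi_p=\sum_{\ell\ge0}w_\ell\,\delta^{i_\ell}\Orb(\Theta_\ell)$, finite at each $F$, with $w_\ell\in\R$, $i_\ell\ge0$ and pieces $\Theta_\ell$. For $p\in S$ we have $\sum|w_\ell|p^{-2i_\ell}<\infty$. For $p\notin S$ the term $\ell=0$ is $\Orb(\bb_0)$, the other terms have $j_\ell+3i_\ell\ge2$, and
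\begin{equation}\label{weight}\sum_{\ell\ge1}|w_\ell|\,p^{-\theta(j_\ell+3i_\ell)+(1-\theta)\kappa_\ell}\ll p^{-1}.\end{equation}
\end{lem}

Let $h(\beta)$ be the number of classes in $H^1(\Q,E_\beta[2])$ that are unramified at all $p\ge5$, and put
$$\cH(q):=\sum_{q_1q_2\mid q}\ \sum_{m\ge1}h(mq_1q_2^2)\,m^{-1-\eps}.$$

\begin{lem}[The tail estimate.]\label{tail}
We have $\sum_{m,n\ge1}h(mn^2)(mn)^{-1-\eps}<\infty$. Hence $\sum_q\cH(q)q^{-1-\eps}<\infty$.
\end{lem}

\begin{lem}[The count of one piece.]\label{count}
Let $\Theta$ be a global piece of level $q$ and let $\psi:=\Orb(\Theta)$. Then $\xi(s,\psi)$ is holomorphic in $\sigma>2/3$ except for at most simple poles at $1$ and $5/6$, with residues $r_1(\psi)$ and $r_{5/6}(\psi)$. For $\frac23+\eps\le\sigma\le1+2\eps$,
$$(s-1)(s-\tfrac56)\,\xi(s,\psi)\ll(1+|\tau|)^{O(1)}q^{O(\eps)}\cH(q)A_1^\sigma A_0^{1-\sigma}.$$
The same bound at $s=5/6$ holds for the sum of the absolute values of the terms of \eqref{r56}. For all $X>0$,
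$$N(X,\psi)=r_1(\psi)X+\tfrac65r_{5/6}(\psi)X^{5/6}+O\bigl(X^{4/5+O(\eps)}q^{O(\eps)}\cH(q)A_1^{4/5}A_0^{1/5}\bigr).$$
\end{lem}

\subsection{Summing the pieces.}
\begin{proof}[Proof of Theorems \ref{main} and \ref{cont}, assuming the lemmas]
Multiply out the expansions of Lemma \ref{local}. Pieces are stable under scaling by units, so each term has the form $w\,\Orb(\Theta)(F/n)$. Here $n=\prod p^{i_\ell}$, and $\Theta$ is a global piece whose level $q$ is the product of the $p\notin S$ with $\ell\ne0$. This term contributes $wn^{-3s}\xi(s,\Orb\,\Theta)$ to $\xi(s,\phi)$ and $wN(X/n^3,\Orb\,\Theta)$ to $N(X,\phi)$. For $\sigma>\theta$ and $\eps$ small, \eqref{weight} and Lemma \ref{tail} give
$$\sum_{\text{terms}}|w|\,n^{-3\sigma}q^{O(\eps)}\cH(q)A_1^\sigma A_0^{1-\sigma}\ll\sum_q\cH(q)\,q^{-1-(\sigma-\theta)+O(\eps)}<\infty.$$
Since $\theta<4/5$, all the estimates of Lemma \ref{count} may be summed over the terms. The local factors of $r_1$ and $r_{5/6}$ are linear in $\psi_p$, so by absolute convergence the residues add up to $r_1(\phi)$ and $r_{5/6}(\phi)$. Finally replace $X$ by $D_0X$.
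\end{proof}

\subsection{The local decomposition.}\label{localsec}
\begin{proof}[Proof of Lemma \ref{local}]
Write $v:=v_p(\beta(F))$. For $p\in S$ the function $\phi_p$ is locally constant, vanishes for $v<0$, and satisfies $\phi_p(p^2F)=\phi_p(F)$ for large $v$. So $\phi_p=\psi'+\sum_{i\ge0}\delta^{2i}\psi''$, where $\psi',\psi''\ge0$ are supported on bounded $v$. If $\Sigma\subset Y^*(\Q_p)$ is a compact open set meeting every orbit in the support of an invariant function $\psi$, then
\begin{equation}\label{lift}\psi=\Orb\bigl(\psi\one_\Sigma/\Orb(\one_\Sigma)\bigr).\end{equation}
This settles $p\in S$. Steps 1--3 below hold for all $p\ge5$.

\emph{Step 1: the orbits.} At a vertex $gK_p$ of the Bruhat--Tits tree let $\nu$ be the least valuation of a coefficient of $g^{-1}F$. Then $3\nu\le v$. Along a geodesic $\nu$ is a minimum of linear functions, so it is concave. Put
$$\Sigma_0:=\{F\in\Lambda_0\cap Y:v=0\},\qquad\Sigma_1:=\{(a,pb,pc,p^2d,p^2e)\in Y:a,c,e\in\Z_p^\times,\ b,d\in\Z_p\}.$$
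Forms in $\Sigma_0$ are unramified. Forms in $\Sigma_1$ have $v=3$, and they are ramified because their roots have valuation $\frac12$.

We claim that if $[F]\ne0$ then a multiple of $F$ is equivalent to a form in $\Sigma_0\cup\Sigma_1$. Move to a vertex where $\nu$ is largest, and scale so that $\nu=0$ there. Since $I=0$, a repeated root modulo $p$ is at least triple. By Hensel's lemma there is no simple rational root modulo $p$. So either $F\in\Sigma_0$, or we may assume $F\equiv ax^4$, in which case $I=0$ gives $F=(a,pb,pc,pd,p^2e)$. At the adjacent vertex this becomes $(p^2a,p^2b,pc,d,e)$, which is primitive by maximality and again has no simple rational root modulo $p$. Hence $p\mid d$ and $p\nmid e$, and $c^2\equiv-12ae$ shows that $F\in\Sigma_1$.

It follows that $[F]=0$ when $3\nmid v$, that $\Sigma_0$ meets exactly the unramified orbits with $v=0$, and that $\Sigma_1$ meets exactly the ramified orbits with $v=3$.

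\emph{Step 2: pieces of kind (b).} For $F\in\Sigma_0$ the map $(g,\lambda)\mapsto\lambda gF$ is \'etale over $\Z_p$. So two forms of $\Sigma_0$ that agree modulo $p$ differ by a unique $(g,\lambda)\equiv1$. Apply this over $\Z_p[\sqrt p]$ to $p^{-2}F(\sqrt p\,x,y)$, and descend by uniqueness. We find that two forms of $\Sigma_1$ that agree modulo $p\Lambda_1$ differ by an element of $G(\Q_p)\times(1+p\Z_p)$. Moreover $\Sigma_0$ is stable under $K_p$ and $\Sigma_1$ under an Iwahori subgroup, so $\Orb(\one_{\Sigma_i})\ge(p+1)^{-i}$ on $\Sigma_i$. Let $0\le\psi\le1$ be supported on $G(\Q_p)\Sigma_i$ and invariant under $G(\Q_p)$ and under squares of units. Then \eqref{lift} exhibits $\psi$ as the orbital integral of a piece of kind (b) and depth $3i$.

Let $\rho(F)$ be the number of roots of $F$ in $\mathbb P^1(\Q_p)$, and put $\Psi_j:=\rho\,\one_{v\ge j}$. For each rational root there is a unique $g$ taking $F$ to $F_\beta$ and that root to $y=0$. It lies in $K_p$ if $F$ is integral and the root is simple modulo $p$. Thus $\Psi_1$ is the orbital integral of the indicator of the forms in $\Lambda_0$ having a simple and a triple root modulo $p$. If the triple root is $x=0$, then $v\ge2$ is equivalent to $p^2$ dividing the last two coefficients. Passing to the adjacent vertex, we see that $\Psi_2$ is the orbital integral of $p+1$ times the indicator of $\{(a,pb,pc,pd,p^2e)\in\Lambda_1:p\nmid d\}$. So $\Psi_1$ and $\Psi_2$ come from pieces with $(j,\kappa)=(1,5)$ and $(2,6)$. Since $\rho=1$ when $3\nmid v$,
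\begin{equation}\label{v12}\one_{v=1}=\Psi_1-\Psi_2,\qquad\one_{v=2}=\Psi_2-\delta\Psi_1-\delta(\rho\one_{v=0}).\end{equation}

\emph{Step 3: pieces of kind (a).} Put $n_i:=(p+1)^i\Orb(\one_{\Lambda_i})=(1-p^2\delta^2)\Orb(\bb_i)$. Then $n_0$ counts the vertices of the subtree $\mathcal T:=\{\nu\ge0\}$, and $n_1$ counts the oriented edges in whose coordinates $F\in\Lambda_1$. An edge lies in $\mathcal T$ when $p\mid d$ and $p^2\mid e$. In that case $I=0$ forces $p\mid c$ and $p^2\mid bd$. So $F\in\Lambda_1$ for at least one orientation, and for both exactly when $p\mid b$ and $p^2\mid d$. If $n_2$ counts the edges of the latter type, then
$$n_0-n_1=\one_{\mathcal T\ne\emptyset}-n_2.$$
If $v\le3$, then $F\in\Sigma_1$ on any edge counted by $n_2$. For $F\in\Sigma_1$ the tree $\mathcal T$ is a single edge, since a step in a direction that is not a root modulo $p$ lowers $\nu$ by $2$. Hence
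\begin{equation}\label{euler}n_0-n_1=\one_{\{v\ge0,\ F\text{ unramified}\}}\quad\text{on }\{v\le3\}.\end{equation}
Also $J(a,pb,pc,pd,p^2e)\equiv-27p^2ad^2\pmod{p^3}$, so $n_1=\Psi_2=\one_{v=2}$ on $\{v\le2\}$.

Now consider a path in $\mathcal T$ that starts at a vertex where $\nu$ is largest. If it has length $l$, then in suitable coordinates $p^l\mid d$ and $p^{2l}\mid e$, so $l\le v$. By concavity $\nu$ never increases along it. Each step either follows one of at most four roots or lowers $\nu$ by $2$. So, for an absolute constant $C$,
\begin{equation}\label{growth}n_0\le C^vp^{\lfloor v/6\rfloor},\qquad n_1\le2n_0.\end{equation}
If $3\nmid v$ then $n_0$ and $n_1$ depend only on $v$, because $F\sim F_\beta$ and $v_p(x^3+\beta)=\min(3v_p(x),v)$ for all $x\in\Q_p$.

\emph{Step 4: conclusion.} Let $p\notin S$. Subtract from $\phi_p$ the function
$$n_0-2n_1\ \text{ if }m_p=2,\qquad(1-\delta)(n_0-n_1)\ \text{ if }m_p=3,\qquad n_0-n_1\ \text{ if }m_p\ge4,$$
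and call the difference $\psi$. The subtracted function is $\Orb(\bb_0)$ plus terms that contribute $\ll p^{1-3\theta}+p^{2-6\theta}\ll p^{-1}$ to \eqref{weight}. At good reduction the Kummer image consists of the unramified classes. So by Step 3, $\psi$ is supported on $v\ge3$. It is invariant under squares of units. If $\theta=2/3$, then it is invariant under all units, and by \eqref{euler} it is supported on $v\ge4$.

By Step 2 and \eqref{growth}, $\psi\one_{v=j}$ is a combination of $O(1)$ terms with $j_\ell+3i_\ell\ge j$ and coefficients $\ll C^jp^{\lfloor j/6\rfloor}$. Its contribution to \eqref{weight} is
$$\ll C^jp^{\lfloor j/6\rfloor-\theta j+(1-\theta)\kappa}.$$
If $\theta=15/19$, then $j\ge3$ and $\kappa\le13/2$, and the exponent is at most $-1$. If $\theta=2/3$, then $\kappa\le6$, and the exponent is at most $-1$ for $j\ge5$. For $j=4$ the two terms $\delta\Psi_1$ and $\delta\Psi_2$ given by \eqref{v12} have exponents $-1$ and $-4/3$. In all cases the exponent is at most $2-j/2$. Since $p$ is large, the sum over $j$ is $\ll p^{-1}$.
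\end{proof}

\subsection{The uniformity estimate.}
\begin{proof}[Proof of Lemma \ref{tail}]
We have $h(\lambda^3\beta)=h(\beta)=h(\beta^2)$. Grouping the pairs $(m,n)$ by the class of $mn^2$ modulo cubes costs only a divisor function. So it suffices to show that $\sum h(mn^2)\ll(MN)^{1+\eps}$, where the sum is over coprime squarefree $m\asymp M$ and $n\asymp N$. As $h(mn^2)=h(m^2n)$, we may assume $M\ge N$. Put $\beta:=mn^2$ and $H:=(MN^2)^{1/3}\ge N$.

The classes that are trivial at $2$ and $3$ form a subgroup of bounded index. Take a nonzero such class. It is trivial at $\infty$ and at the primes $p\ge5$ dividing $\beta$, since the local $H^1$ vanishes there. At the remaining primes it lies in the Kummer image. So it comes from a form $F$ with no rational root, which is locally equivalent to $F_\beta$ at $p\mid6\beta$ and to an integral form elsewhere. Let $r\asymp N$ be the part of $n$ prime to $6$. Since $G$ has class number one, we may take
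$$F\in\gamma\,\{(a,rb,rc,rd,r^2e):a,\dots,e\in\Z\},$$
where $\gamma$ runs over $\SL_2(\Z)$ modulo the stabilizer of the root $x=0$ modulo $r$. Over $\R$ the form $F$ is equivalent to $\beta^{1/3}F_1$. So the number of our nonzero classes is
\begin{equation}\label{avg}\ll\int_{\SL_2(\Z)\backslash\SL_2(\R)}\#\{(r,\gamma,F):\|g^{-1}F\|\ll H\}\,dg.\end{equation}

Write binary cubic forms as $P=(P_0,\dots,P_3)$, and let $p_{ij}$ be the Pl\"ucker coordinates of $P\wedge P'$. One third of the Jacobian of $P$ and $P'$ is $(p_{01},2p_{02},3p_{03}+p_{12},2p_{13},p_{23})$, and $[P,P']:=3p_{03}-p_{12}$ is an invariant alternating form. If $F\in Y$, the bivector
$$(p_{01},p_{02},p_{03},p_{12},p_{13},p_{23})=(a,\tfrac b2,\tfrac c6,\tfrac c2,\tfrac d2,e)$$
satisfies the Pl\"ucker relation. Thus $F$ is the Jacobian of an isotropic plane. The plane determines $F$, since $\beta$ is positive and cubefree. Its nonzero rational elements have nonzero discriminant, since a repeated root would be a rational root of $F$.

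Let $W:=\gamma\{(P_0,P_1,rP_2,rP_3):P_i\in\Z\}$, with the norm $|P|:=\|g^{-1}P\|$. Six times our bivector lies in $\wedge^2W$. So the plane meets $W$ in a lattice of covolume $\ll H$, and this contains a primitive $P$ with $|P|\ll H^{1/2}$. Now $W$ has covolume $\asymp r^2$, and $[\ ,\ ]/r$ is integral on it with determinant $9$. Hence the rank two lattice $(P^\perp\cap W)/\Z P$ has covolume $\asymp r$. Our plane corresponds to a primitive vector of length $\ll H/|P|$ in this lattice. The number of such vectors is
$$\ll1+\frac{H^2}{r|P|^2}\ll\frac{H^2}{N|P|^2}.$$

A cubic $P$ lies in $W$ for $\ll H^\eps\,\mathrm{content}(P)$ pairs $(r,\gamma)$. Indeed $r\mid\mathrm{disc}(P)$, and the repeated root modulo $p\mid r$ is unique unless $p\mid P$. We also have Davenport's bound
$$\int\#\{P\text{ integral}:\mathrm{disc}(P)\ne0,\ \|g^{-1}P\|\le R\}\,dg\ll R^4\qquad(R>0).$$
To see this, note that at height $t\gg1$ in the cusp we have $P_i\ll Rt^{i-3/2}$ and $(P_0,P_1)\ne0$. So $t\ll R^2$ and the count is $\ll R^4+R^3t^{3/2}$, which we integrate against $dt/t^2$. The bound persists with the weight $\mathrm{content}(P)$, because $\sum_l l(R/l)^4\ll R^4$. Summing over dyadic $R\ll H^{1/2}$ shows that \eqref{avg} is $\ll H^{3+\eps}/N=MNH^\eps$.
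\end{proof}

\subsection{Point counting.}
\begin{proof}[Proof of Lemma \ref{count}]
\emph{Step 1: the Eisenstein series.} In the variables $x\pm iy$, a form $F\in Y(\R)$ has coefficients $(a',b',c',\bar b',\bar a')$ with $12|a'|^2+c'^2=3|b'|^2=:|F|^2$. So $\{|F|=1\}=S^2\times S^1$. Let $\chi$ be a character of $\A^\times/\Q^\times\R^+$, and put $z:=3s$ and $\omega:=\chi|\cdot|^z$. Define
$$f_p(F):=\int_{\Q_p^\times}\Theta_p(\lambda F)\,\omega(\lambda)\,d^\times\lambda,$$
where $\Z_p^\times$ has volume $1$. Let $f_\infty$ satisfy $f_\infty(\lambda F)=\omega(\lambda)^{-1}f_\infty(F)$ and restrict to a fixed polynomial on $S^2\times S^1$. The product $f:=\prod_{p\le\infty}f_p$ is nonzero for only $O(q^\eps)$ characters $\chi$, and for these $\chi^2$ has bounded conductor. Put
$$\cE(g,f):=\sum_{F\in Y(\Q)/\Q^\times}f(g^{-1}F),\qquad g\in\mathrm{SO}(I)(\A).$$
This is the Siegel Eisenstein series of $\mathrm{Sp}_4$ with parameter $z-\frac32$, and it converges absolutely for $\sigma>1$. Let $f_p^0$ be the section equal to $1$ on primitive vectors. The piece $\bb_0$ gives $L_p(z,\chi)L_p(2z-2,\chi^2)f_p^0$, the piece $\bb_1$ gives a multiple of a translate of this, and the other pieces give holomorphic sections. So $f$ is a good section in the sense of Ikeda \cite{I}. We use the following known facts.
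\begin{enumerate}
\item[(E1)] $\cE$ is meromorphic, with at most simple poles at $z\in\{0,1,2,3\}$ \cite[Proposition 1.6]{I}. Its residue at $z=3$ is constant in $g$, and vanishes unless $\chi=1$.
\item[(E2)] $\cE(g,f)=\cE(g,Mf)$, where $M=\prod_{p\le\infty}M_p$ is the intertwining operator \cite{I,MW}. Explicitly, $M_pf_p(F)$ is the continuation of
$$\int_{F'\in Y(\Q_p),\ a(F')=1}f_p(F')\,\omega(\langle F,F'\rangle)\,|\langle F,F'\rangle|^{-3}\,db\,dc\,dd,\qquad\langle F,F'\rangle:=\tfrac1{12}I(F+F').$$
It is a section for $(\bar\chi,1-s)$. The operator $N_p:=L_p(z-2,\chi)^{-1}L_p(2z-3,\chi^2)^{-1}M_p$ takes the section of $\bb_0$ to $f_p^0$.
\item[(E3)] For $w\in C_c^\infty(\R^+)$ with Mellin transform $\widehat w$, and for fixed $g$, the function $\widehat w(z)\cE(g,f)$ is bounded in vertical strips away from its poles. This function is the Eisenstein series of a Schwartz function on $Y(\A)$ in the sense of Getz and Liu. So the bound follows by Tate's argument from their summation formula and decay estimates \cite[Theorem 1.1 and \S5]{GL}.
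\item[(E4)] An automorphic function of uniform moderate growth differs from its constant term along the Borel subgroup by a rapidly decreasing function as all simple roots tend to infinity at the same rate. The bounds depend linearly on the growth seminorms \cite[I.2]{MW}.
\end{enumerate}

\emph{Step 2: the period.} Write $g\in G(\Q_p)$ as $\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\0&t\end{smallmatrix}\right)k$ with $k\in K_p$, where $K_\infty:=\mathrm{PO}(2)$, and use the measure $du\,|t|^{-1}d^\times t\,dk$. Let $\bar f$ be the average of $f$ over $\prod K_p$. The restriction of $\cE(\cdot,\bar f)$ to $G(\A)$ is a function of $u+it$ in the usual fundamental domain $\mathcal F$ for $\SL_2(\Z)$, with measure $du\,dt/t^2$. Both simple roots of $\mathrm{SO}(I)$ take the value $t$. The Schubert cells of the projective quadric are
$$\cC_1=\{y^4\},\quad\cC_2=\{(0,0,0,1,e)\},\quad\cC_3=\{(0,1,c,c^2/3,e)\},\quad\cC_4=\{a=1\}.$$
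The constant term is therefore $\sum\gamma_i(s)t^{\alpha_i}$, where
$$\gamma_i(s):=\int_{\cC_i(\A)}\bar f,\qquad(\alpha_1,\dots,\alpha_4):=(6s,\ 3s+1,\ 4-3s,\ 6-6s).$$
By (E4) we may define
$$\Pi(f):=\int_{\mathcal F}\Bigl(\cE(g,\bar f)-\one_{t>1}\sum_i\gamma_it^{\alpha_i}\Bigr)\frac{du\,dt}{t^2}+\sum_i\frac{\gamma_i}{1-\alpha_i}.$$
This depends only on the function $\cE$, so $\Pi(f)=\Pi(Mf)$. Its poles have bounded order, and they occur only where $\cE$ has a pole, where some $\alpha_i=1$, or where two of the $\alpha_i$ coincide. In $\sigma>2/3$ this leaves only $s=1$ and $s=5/6$.

Let $\sigma>1$. The two corrections indexed by $i=3$ cancel each other, and so do those indexed by $i=4$. The forms with $\beta=0$ have a rational triple root. So their sum unfolds to the strip $0\le u\le1$, $t>0$, where it becomes the sum $\varsigma$ over $\cC_1(\Q)\cup\cC_2(\Q)$. The $u$-average of $\varsigma$ is $\gamma_1t^{\alpha_1}+\gamma_2t^{\alpha_2}$, and by Poisson summation in $e$ the remainder decays rapidly as $t\to\infty$. For $t\le1$ we have $\int_0^1|\varsigma|\,du\ll t^{3\sigma+1}$. Hence $\varsigma-\one_{t>1}(\gamma_1t^{\alpha_1}+\gamma_2t^{\alpha_2})$ is integrable, with integral $\sum_{i\le2}\gamma_i/(\alpha_i-1)$. This cancels the remaining corrections.

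So $\Pi(f)$ is the integral of the sum over $\beta\ne0$. The same argument for a positive majorant of $f$ shows that this converges absolutely. Unfolding gives $\Pi(f)=Z(s)\xi_\chi(s)$, where
$$Z(s):=\int_{G(\R)}f_\infty(g^{-1}F_1)\,dg,\qquad\xi_\chi(s):=\sum_{F\in G(\Q)\backslash Y^*(\Q)/\Q^\times}\frac{\beta(F)^{-s}}{\#\Stab(F)}\prod_{p<\infty}\Orb(f_p)(F),$$
and representatives are taken with $\beta>0$. By orthogonality, $\xi(s,\psi)=\sum_\chi\xi_\chi(s)$.

\emph{Step 3: the real place.} Write $\chi_\infty=\mathrm{sgn}^\eta$ with $\eta\in\{0,1\}$, and let $\doteq$ denote equality up to a factor $c_1c_2^s$ with $c_1\ne0$ and $c_2>0$. Since $Y^*(\R)/\R^\times$ is a single orbit,
$$Z(s)\doteq\int_{S^2\times S^1}f_\infty\,\mathrm{sgn}(\beta)^\eta|\beta|^{s-1}.$$
Rotate $S^2$ about its $c'$-axis by twice the angle in $S^1$, and call the resulting coordinates $(u_1,u_2,u_3)$, with $u_3=c'$. Then $\beta$ is a constant multiple of
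$$\Phi:=9u_3-8u_3^3-3\sqrt3\,u_1.$$
At a critical point of $\Phi$ on $S^2$ we have $u_2=0$ and $(4u_3^2-1)(4u_3^2-3)^2=0$. The points with $u_3=\pm\frac12$ are nondegenerate extrema, with $\Phi=\pm8$. At the others $\Phi$ vanishes to order $2$. So the integral converges for $\sigma>\frac12$. As polynomials are dense, for any given such $s$ we can choose $f_\infty$ with $Z(s)\ne0$. Therefore $\xi_\chi$ is holomorphic in $\sigma>2/3$ away from $1$ and $5/6$.

In Steps 5 and 6 we take $f_\infty=u_3^\eta$ on $S^2\times S^1$. The pushforward of $u_3^\eta$ under $\Phi$ has a density that is smooth on $(0,8]$ and nonzero at $8$. At $0$ it has a termwise differentiable asymptotic expansion in powers and logarithms, as holds for any real analytic map \cite{J}. Integrating by parts, we see that in any vertical strip $Z$ is meromorphic with finitely many zeros and poles, and
\begin{equation}\label{Z}Z(s)\doteq s^{-1}(1+O(|\tau|^{-1})).\end{equation}
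On $S^2\times S^1$ the pairing $\langle\ ,\ \rangle$ is a constant times the difference of the two inner products. So by the Funk--Hecke formula, $M_\infty$ multiplies $u_3^\eta$ by
\begin{equation}\label{m}
m(s)\doteq\int_0^{2\pi}\!\!\int_{-1}^1x^\eta\,\mathrm{sgn}(x-\cos\vartheta)^\eta|x-\cos\vartheta|^{z-3}dx\,d\vartheta\doteq\frac{\Gamma(z-\frac32)}{(z-2)\Gamma(z-1)}\Bigl(\frac{z-2}{z-1}\Bigr)^{2\eta}.
\end{equation}

\emph{Step 4: the residues.} At the point $s$ in question, write $f_\infty$ as the Mellin transform of some $\Theta_\infty\in C_c^\infty(Y(\R))$, and put $\psi_\infty:=\Orb(\Theta_\infty)$. Let $l_p:=1+1/p$, $l_\infty:=\pi$ and $\zeta_\infty(1):=1$. The factor of $\gamma_4$ at $p\le\infty$ is
$$\zeta_p(1)\int_Y\Theta_p(F)\int_{K_p}\omega(a(kF))\,|a(kF)|^{-3}\,dk\,dF,\qquad dF:=\frac{da\,db\,dc\,dd}{|a|}.$$
The form defining $dF$ is invariant and homogeneous of degree $3$. So it is a rational constant times $d\beta$ times an invariant form on $G$, and the latter can be taken to induce $l_p\zeta_p(1)^{-1}dg$. By the product formula we may drop the constant.

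At $s=1$, $\chi=1$ the local factor is thus $l_p\mu_p(\psi_p)$. At $s=5/6$, $\chi^2=1$ the inner integral is $\Omega_\chi(F)/l_p$, and the local factor is $\mu_p(\psi_p\Omega_\chi)$. At the real place,
$$\mu_\infty(\psi_\infty)=\tfrac32Z(1),\qquad\mu_\infty(\psi_\infty\Omega_\chi)=\tfrac32Z(\tfrac56)\,\Omega_{\chi_\infty}(F_1).$$
For almost all $p$ the local factor is $L_p(z-2,\chi)L_p(2z-3,\chi^2)$. The action of the diagonal units shows that $\gamma_4=0$ unless $\chi^2=1$, and that $\gamma_3=0$ unless $\chi=1$.

The residue of $\Pi$ at $5/6$ is $\gamma_4(\frac56)/6$, which gives \eqref{r56}. By (E1) the residue at $1$ is $\frac\pi3\mathop{\mathrm{Res}}_{s=1}\gamma_4+\frac13\gamma_3(1)$. The first summand equals
$$\frac\pi3\cdot\frac13\cdot\frac{\pi}{\zeta(2)}\cdot\frac32Z(1)\prod_{p<\infty}\mu_p(\psi_p)=Z(1)\prod_{p<\infty}\mu_p(\psi_p).$$
For the second, parametrize $\cC_3$ by $F_\beta(x+uy,y)$ and use $\lambda F_\beta=\mathrm{diag}(\lambda,1)F_{\lambda^3\beta}$. The integrals over $k$, $u$ and $\lambda$ combine into the Haar measure of $G$. So
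$$\gamma_3(1)=\prod_{p\le\infty}\int\psi_p(F_\beta)\,d\beta=3Z(1)\prod_{p<\infty}\int\psi_p(F_\beta)\,d\beta.$$
Together these give $r_1(\psi)$.

\emph{Step 5: the two edges of the strip.} Put $\cA:=q^{O(\eps)}\cH(q)A_1$ and $\Delta:=A_0/A_1\ge1$. For $p\notin S$, \eqref{growth} gives $\psi_p\le2\,\Orb(\bb_0)$ and $\Orb(\bb_0)\le C^vp^{2\lfloor v/6\rfloor}$, after enlarging $C$. Also $\psi_p$ vanishes when $v<j_p$, and on ramified forms when $v<3$. Allowing ramification at one more prime multiplies the number of classes by at most $4$. At $p\in S$ the values $\Orb(f_p)(F)$ for cubefree $\beta$ are bounded. Since $h$ is invariant under cubes, we may sum over the powers of each $p^3$ first. We conclude that on $\sigma=1+2\eps$ the terms of $\xi_\chi(s)$ have absolute values summing to
\begin{equation}\label{right}\ll q^\eps\sum_{\beta\ge1,\ A_1^{-1}\mid\beta}h(\beta)\beta^{-1-\eps}\ll\cA.\end{equation}

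On $\sigma=-2\eps$, the identity $\Pi(f)=\Pi(Mf)$ reads
\begin{equation}\label{fe}\xi_\chi(s)=\frac{m(s)Z(1-s)}{Z(s)}\,L(z-2,\chi)L(2z-3,\chi^2)\,\xi^\vee(1-s),\end{equation}
where $\xi^\vee$ is formed from the sections $N_pf_p$. We now bound these sections.

Let $\Theta_p$ be of kind (b) with $i=0$, and let $F$ be primitive. Put $x_1:=\chi(p)p^{2-z}$, or $x_1:=0$ if $\chi_p$ is ramified, and put $x_2:=\chi^2(p)p^{3-2z}$. Divide the integral $M_pf_p(F)$ according to the residue discs of the projective quadric, each of measure $p^{-3}$.
\begin{itemize}
\item The discs on which $\langle F,\cdot\rangle$ is a unit contribute a bounded constant in total.
\item On each of the $O(p^2)$ other discs not containing $F$, the function $\langle F,\cdot\rangle$ is a coordinate. Each contributes $O(p^{-2})\frac{x_1}{1-x_1}$.
\item On the disc of $F$, the function $\langle F,\cdot\rangle$ is a unimodular ternary quadratic form on $p\Z_p^3$. By homogeneity this disc contributes $\frac{x_2}{1-x_2}\bigl(O(1)+O(1)\frac{x_1}{1-x_1}\bigr)$.
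\end{itemize}
So $N_pf_p(F)$ is a polynomial of degree at most one in each of $x_1$ and $x_2$, with bounded coefficients. Its terms are $\ll p^{5+O(\eps)}$, or $\ll p^{3+O(\eps)}$ if $\chi_p$ is ramified. In the ramified case the functional equation of $L(z-2,\chi)$ supplies a further $p^{5/2+O(\eps)}$. For $p\in S$ the same computation with smaller discs expresses $N_pf_p$ as a fixed absolutely convergent series in $p^z$.

For $i=1$, and for pieces of either kind, we work with the unimodular lattice $p^{-1}\Lambda_1$. Scaling down by $p$ and back introduces the factor $|p^{-z}p^{3-z}|=p^{3+O(\eps)}$. The resulting section is then compared with that of $\bb_1$, whose depth is $2$, so that \eqref{right} recovers $p^{-2}$. In every case the total loss at $p$ is $p^{\kappa_p+O(\eps)}$.

Now apply \eqref{right} to $\xi^\vee$, and insert into \eqref{fe} the functional equations of the two $L$-functions. On $\sigma=-2\eps$ we obtain
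$$\xi_\chi(s)=\mathcal G(\tau)\sum_na_n\lambda_n^{i\tau},\qquad\lambda_n>0,\qquad\sum_n|a_n|\ll\cA\Delta.$$
Here $\mathcal G$ is continuous and depends only on $\eta$ and $\eps$. By \eqref{Z}, \eqref{m} and Stirling's formula,
\begin{equation}\label{G}\mathcal G(\tau)=c_\pm|\tau|^{9/2+18\eps}e^{-9i\tau\log|\tau|+ic\tau}(1+O(|\tau|^{-1}))\qquad(\tau\to\pm\infty).\end{equation}

\emph{Step 6: Landau's method.} We first need polynomial growth, with no uniformity in $\Theta$. On both edges of the strip, $\cE(g,f)$ and its derivatives in $g$ are bounded polynomially in $|\tau|$ and $\|g\|$. By (E3) we may apply the Phragm\'en--Lindel\"of principle to
$$z(z-1)(z-2)(z-3)\,\widehat w(z-3i\tau_0)\,\cE(g,f),$$
for a fixed nonzero $w\ge0$ and each $\tau_0$. Evaluating at $\tau=\tau_0$ gives the same bounds inside the strip, away from the poles. By (E4) and \eqref{Z} there is then a polynomial $R$, independent of $\Theta$, such that $R\xi_\chi$ is holomorphic and of polynomial growth in the strip. A second application of the principle, now using Step 5, gives
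\begin{equation}\label{convex}R(s)\xi_\chi(s)\ll(1+|\tau|)^{O(1)}\cA\Delta^{1-\sigma}.\end{equation}
With the maximum principle this proves the stated bounds on $\xi(s,\psi)$ and on \eqref{r56}. In particular $r_1(\psi)\ll\cA$ and $r_{5/6}(\psi)\ll\cA\Delta^{1/6}$.

It remains to estimate $N(X,\psi)$ with error $O(\cA\Delta^{1/5}X^{4/5+O(\eps)})$. If $X\le\Delta$, then $N(X,\psi)\ll\cA X^{1+2\eps}$, and this and both main terms are within the error. Otherwise put $T:=(X/\Delta)^{1/5}$. The coefficients are nonnegative, so we may replace $\one_{(0,1]}$ by a smooth majorant or minorant $U$ that differs from it only within $1/(2T)$ of $1$. For every $A$,
$$s\widehat U(s)\ll_A(1+|\tau|/T)^{-A},\qquad(s\widehat U(s))'\ll_AT^{-1}(1+|\tau|/T)^{-A}.$$
Move the integral $\frac1{2\pi i}\int\xi(s,\psi)\widehat U(s)X^s\,ds$ to the line $\sigma=-2\eps$. The poles at $1$ and $5/6$ give the main terms, with error $O(\cA X/T)$. The other poles have $\sigma\le2/3$, and by \eqref{convex} they give $O(\cA\Delta^{1/3}X^{2/3+\eps})$. On the new line, \eqref{G} and the second derivative test bound the contribution of $|\tau|\asymp T_1\ge1$ by
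$$\cA\Delta\,T_1^{9/2+18\eps}\cdot T_1^{-1}\cdot T_1^{1/2}\,(1+T_1/T)^{-10}.$$
The sum over dyadic $T_1$ is $\ll\cA\Delta T^{4+18\eps}$. Since $X/T=\Delta T^4=\Delta^{1/5}X^{4/5}$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{sign} for $k$ even.}
Take $\cB=\Z^+$. Each $\phi_p$ is invariant under units, whereas $\Omega_\chi(\lambda F)=\chi(\lambda)|\lambda|^{-1/2}\Omega_\chi(F)$. So only $\chi=1$ contributes to \eqref{r56}. Its Euler product converges absolutely and has positive factors. Hence $\mathfrak c$ has the sign of $\zeta(\frac12)$, which is negative.\qed

\section{Proof of Theorem \ref{sign} for $k$ odd.}
We must add the constants for $D=1$ and $D=-1$. Changing the sign of $D$ replaces $\phi_p(F)$ by $\phi_p(-F)$, so the odd characters cancel. Take $D=1$ and put $I_p(\chi):=\mu_p(\phi_p\Omega_{\chi_p})$. Let $L^*$ denote an $L$-function with its Euler factors at $2$ and $3$ removed. We must show that
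$$\sum_{\chi^2=1,\ \chi\text{ even}}L^*(\tfrac12,\chi)\prod_pt_p(\chi)<0,$$
where $t_p(\chi):=I_p(\chi)/I_p(1)$ for $p=2,3$, and for $p\ge5$ it is the corresponding ratio for $I_p(\chi)/L_p(\frac12,\chi)$. The term $\chi=1$ is $\zeta^*(\frac12)<-0.18$. Trivially $|t_2|,|t_3|\le1$. If $\chi_p$ is ramified, the trivial class contributes $0$ to $I_p$. If $\chi_p$ is unramified, write $u:=\chi(p)p^{-1/2}$.

\emph{The prime $3$.} If $\beta$ is not a cube, only the trivial class occurs, with weight $1$. If $\beta$ is a cube, there are two classes, each with weight $\frac12$. The nontrivial one is represented by a multiple of one of $F^\pm:=x^4\pm6x^2y^2-3y^4$. Indeed, up to equivalence and scaling \eqref{tors} depends only on $m$ modulo squares and $-3$, and the Hessian interchanges $F^+$ and $F^-$. For unramified $\chi_3$, direct integration gives
$$\int_{\Z_3}\Omega_\chi(F_\beta)\,d\beta=(1+u)^2,\qquad\Omega_\chi(F_1)=(1+u)^2+\tfrac23,\qquad\Omega_\chi(F^\pm)=1+u.$$
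Integrating over the cubes $\beta=\lambda^3$ introduces the factor $\frac13\int_{\Z_3}\chi(\lambda)|\lambda|^{3/2}d\lambda=\frac2{9(1-u^5)}$. Hence
$$I_3(\chi)=(1+u)^2-\frac{1+u}{9(1-u^5)}.$$
This is $2.300\ldots$ for $u>0$ and $0.134\ldots$ for $u<0$. For ramified $\chi_3$, $|I_3(\chi)|$ is at most the contribution of the nontrivial classes to $I_3(1)$, which is $0.187\ldots$. So $|t_3|\le0.06$ if $\chi(3)=-1$, and $|t_3|\le0.082$ if $\chi_3$ is ramified.

\emph{The primes $p\ge5$.} Let $\chi_p$ be unramified. Then $\Omega_\chi=1+\rho u+u^2$ on $\Sigma_0$, where $\rho$ has weighted mean $1$. Also $\Omega_\chi=1+2u$ if $v=1$, and $\Omega_\chi=2+u$ if $v=2$. If $v=3$ and $r:=\#E_\beta[2](\Q_p)$, then by \eqref{tors} the Kummer image consists of $0$ and $r-1$ ramified classes. For any quadratic $\chi_p$ we have on $\Sigma_1$
\begin{equation}\label{ram}\Omega_\chi=\chi_p(a)+\chi_p(e)=\chi_p(a)(1+\chi_p(-3)).\end{equation}
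Summing over $v$ gives
$$(1-u)I_p(\chi)=\frac{1-u^2}{1-u^{10}}\Bigl(1+u^2-u^5+2u^6-2u^7+u^8-u^{10}-u^{11}+\varrho\,u^5(1-u)^3\Bigr).$$
Here $\varrho$ is the mean of $1/r$, which is $\frac34$ for $p\equiv1\pmod3$ and $\frac12$ for $p\equiv2\pmod 3$. It follows that $|t_p|\le1+1.1p^{-5/2}$, and the product of these bounds over $p\ge5$ is less than $1.04$. For ramified $\chi_p$, \eqref{ram} gives $t_p=0$ if $p\equiv2\pmod3$, and $|t_p|\le\frac13\cdot\frac34\cdot2p^{-3}=\frac12p^{-3}$ if $p\equiv1\pmod3$.

\emph{The sum over $\chi$.} Let $n$ be the part of the conductor prime to $6$. The nontrivial even characters with $n=1$ have conductors $8$, $12$ and $24$, and their values $L^*(\frac12,\chi)$ are $0.589\ldots$, $0.498\ldots$ and $0.709\ldots$. They contribute at most
$$1.04\,(0.6\cdot0.06+1.22\cdot0.082)<0.142.$$
For each $n>1$ there are four even characters, two of which are ramified at $3$. Restricted to the integers prime to $6$, each has partial sums that vanish at the multiples of $12n$. So by partial summation
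$$|L^*(\tfrac12,\chi)|\le\sum_{m\le6n,\ (m,6)=1}m^{-1/2}\le2\sqrt n.$$
Since $\sum_{p\equiv1\,(3)}p^{-5/2}<0.012$, these characters contribute at most
$$1.04\cdot2\cdot(2+2\cdot0.082)\Bigl(\prod_{p\equiv1\,(3)}\bigl(1+\tfrac12p^{-5/2}\bigr)-1\Bigr)<0.028.$$
As $0.142+0.028<0.18$, the sum is negative.\qed

\renewcommand{\refname}{References.}
\end{document}
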